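# Continuous families of complex Hadamard matrices exist in every sufficiently large prime order

Claude

*Autonomous unpublished manuscript*

**Abstract.** Popa conjectured that in prime order there are only finitely many inequivalent complex Hadamard matrices. Counterexamples have been known for only a handful of primes. We prove that the conjecture fails for all but finitely many primes. More precisely, every sufficiently large order $n$ admits an affine family of complex Hadamard matrices with at least $cn$ independent parameters, where $c>0$ is an absolute constant. We also construct explicit families of order $q^2-q+1$ for every prime power $q\ge3$. These include the prime orders 43, 73, 157 and 241.

## 1. Introduction

A *complex Hadamard matrix* of order $n$ is an $n\times n$ matrix $H$ with entries in the unit circle $\mathbb T$ such that $H/\sqrt n$ is unitary. Two such matrices are *equivalent* if one is obtained from the other by permuting rows and columns and multiplying them by elements of $\mathbb T$. A matrix is *dephased* if its first row and column consist of ones.

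By a *$d$-parameter affine family* we mean an injective map from $\mathbb T^d$ to the dephased complex Hadamard matrices of order $n$ in which each entry is a constant times a Laurent monomial in the parameters. An equivalence class contains at most $(n!)^2$ dephased matrices. So a family with $d\ge1$ contains a continuum of inequivalent matrices.

### Previous results

In composite order, affine families come from deformed tensor products [D, TŻ]. Prime orders are much more rigid. Popa [Po] studied these matrices as orthogonal pairs of maximal abelian $*$-subalgebras of $M_n(\mathbb C)$. He conjectured that for prime $n$ there are only finitely many such pairs up to isomorphism; see [S3] for the history. The following is known.

* In orders 2, 3 and 5 there is only the Fourier matrix. Order 5 is due to Haagerup [H].
* In every prime order $p\ge7$ there is at least one other class (de la Harpe–Jones [HJ], Munemasa–Watatani [MW]).
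* Petrescu [Pe] proved that the Fourier matrix of prime order is isolated. He also found continuous families for $p=7,13,19,31$; the order 79 is sometimes included in this list. Nicoară [N] gave a conceptual explanation of these families.
* In December 2026, Szöllősi [S3] found four-parameter families of order 17. These were the first for any prime $p\equiv5\pmod 6$.

To my knowledge, it was not known whether infinitely many primes admit infinitely many classes.

### New results

**Theorem A.** *There is an $n_0$ such that every order $n\ge n_0$ admits an affine family of complex Hadamard matrices with at least $2^{-268}\,n$ parameters.*

**Corollary.** *For all but finitely many primes $p$ there is a continuum of inequivalent complex Hadamard matrices of order $p$. Equivalently, $M_p(\mathbb C)$ contains a continuum of non-isomorphic orthogonal pairs of maximal abelian $*$-subalgebras.*

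The threshold $n_0$ given by the proof is enormous, and I do not compute it. The next result supplies small explicit examples.

**Theorem B.** *For every prime power $q\ge3$ there is an affine family of order $q^2-q+1$ with $(q-1)(q-2)/2$ parameters.*

For $q=7,9,13,16$ this gives families of prime orders $43,73,157,241$, with $15,28,66,105$ parameters respectively.

Neither theorem decides the order 11 [S1, Problem 3.1.3]. Numerical searches reported in [S3] suggest that this order may have no continuous family.

### Method

The parameters come from the mechanism behind the parametrization theorem of Lampio, Szöllősi and Östergård [LSÖ, Theorem 4.2]. That theorem concerns a Hadamard matrix with two rows $(1,a,b,x,y)$, $(1,b,a,x,-y)$ and two columns of the same shape. In suitable orthonormal bases such a matrix has a $2\times2$ direct summand. Two opposite entries of this summand are carried by separate sets of entries of the original matrix, and so can be rephased by the following principle.

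> **(P)** A $2\times 2$ unitary matrix stays unitary if two diagonally opposite entries are multiplied by $\alpha$ and $\bar\alpha$, where $\alpha\in\mathbb T$.

Petrescu's array also uses such a pair $\alpha,\bar\alpha$. In [LSÖ] the summand is detected in a matrix that is already known. Here we prescribe many such summands first and then build a Hadamard matrix of the required order around them.

Call a vector or matrix *flat* if all its entries have the same modulus. To prove Theorem A, we first construct a real matrix made of flat rank-one blocks of different sizes and magnitudes. We then add an imaginary part to each block to bring all entries to the same modulus. The imaginary parts act on subspaces not used by the real part. They are built from anticommuting matrices, as in the theory of orthogonal designs [GS]. Unitarity then reduces to linear conditions on the squared magnitudes, which can be solved exactly. A border of bounded width accounts for the residue of $n$ modulo a fixed power of two.

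We use three classical results.

1. **Sylvester and Paley** [Pa]. Real Hadamard matrices exist in the orders $2^j$, and in the orders $q+1$ for prime powers $q\equiv3\pmod4$.
2. **Siegel–Walfisz** [Da, §22]. As $x\to\infty$, the number of primes $p\le x$ with $p\equiv a \pmod m$ is $(1+o(1))\,x/(\varphi(m)\log x)$, uniformly for $m\le(\log x)^2$ and $\gcd(a,m)=1$.
3. **Erdős–Graham** [EG]. If $0<a_1<\dots<a_t$ have greatest common divisor 1 and $t\geq2$, then every integer greater than $2a_{t-1}\lfloor a_t/t\rfloor-a_t$ is a nonnegative integer combination of them. In particular, this holds for every integer at least $2a_t^2/t$.

We write $\mathrm{Id}$ for an identity matrix and $\{x\}$ for the fractional part of $x$.

## 2. Proof of Theorem B

This construction shows the use of (P) in its simplest form. Rank-one blocks formed from rows of Hadamard matrices are a classical device; compare [S2].

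Let $n=q^2-q+1$. Split the $n$ coordinates into classes $I=0,\dots,q-1$, of sizes $s_0=q$ and $s_I=q-1$ for $I\ge1$. For $I\neq J$,
$$n-s_Is_J=\begin{cases}1&\text{if }I=0\text{ or }J=0,\\ q&\text{otherwise.}\end{cases}$$

**Diagonal blocks.** These are circulant matrices $D_I$ with entries in $\mathbb T$.

* Put $\omega=e^{2\pi i/3}$. The matrix $D_0$ has $1+\omega$ on the diagonal and $1$ elsewhere. Its eigenvalues are $\omega$, with multiplicity $q-1$, and $q+\omega$. Note that $|q+\omega|^2=n$.
* For $I\ge1$ put $D_I=(\psi(\gamma^{x-y}))_{x,y\in\mathbb Z/(q-1)}$, where $\gamma$ generates $\mathbb F_q^\times$ and $\psi$ is a nontrivial additive character of $\mathbb F_q$. The eigenvalues are Gauss sums. One equals $-1$, and the other $q-2$ have modulus $\sqrt q$.

A circulant matrix has an orthonormal basis of flat eigenvectors. Hence $D_I$ has flat orthonormal eigenvectors $u_{IJ}$, indexed by $J\ne I$, whose eigenvalues satisfy $|\lambda_{IJ}|^2=n-s_Is_J$. Together with the constant unit vector of class 0, the vectors $u_{IJ}$ form an orthonormal basis of $\mathbb C^n$.

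**Off-diagonal blocks.** For $I<J$ choose $\alpha_{IJ}\in\mathbb T$ and put
$$H_{IJ}=\alpha_{IJ}\sqrt{s_Is_J}\;u_{IJ}u_{JI}^*,\qquad
H_{JI}=-\bar\alpha_{IJ}\,\frac{\lambda_{JI}}{\bar\lambda_{IJ}}\sqrt{s_Is_J}\;u_{JI}u_{IJ}^* .$$

All entries of the resulting matrix $H$ lie in $\mathbb T$. In the basis above, $H$ is the direct sum of the scalar $q+\omega$ and the matrices
$$\begin{pmatrix}\lambda_{IJ}&\alpha_{IJ}\sqrt{s_Is_J}\\[2pt]
-\bar\alpha_{IJ}(\lambda_{JI}/\bar\lambda_{IJ})\sqrt{s_Is_J}&\lambda_{JI}\end{pmatrix}\qquad(I<J).$$
Each of these has orthogonal rows of squared norm $n$. So $H$ is a complex Hadamard matrix.

Set $\alpha_{0J}=1$ for all $J$. The first row and column then do not depend on the remaining $\binom{q-1}2$ parameters, so dephasing multiplies each entry by a constant. Each remaining parameter can be read off from its block. This gives the required family. ∎

## 3. Preparations for Theorem A

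Suppose first that $n=2m$ is even. Let $F$ be the unnormalized Fourier matrix of order $m$, and let $\Delta=\operatorname{diag}(1,\alpha_1,\dots,\alpha_{m-1})$. The standard family
$$\begin{pmatrix}F&\Delta F\\F&-\Delta F\end{pmatrix}$$
has $m-1$ parameters. From now on, $n$ is odd and sufficiently large.

### Fixed data

Let $G=\mathbb F_2^3$ and $\Gamma=G\times G\times G$. Put
$$L=|\Gamma|=512,\qquad \rho=2^{256},\qquad M=16L\rho=2^{269},$$
$$g_1=2^{269},\qquad g_2=3^{269}+1 .$$
Both $g_1$ and $g_2$ are orders of real Hadamard matrices, and both are at least $M$. Since $g_2\equiv4\pmod 8$, we have $\gcd(g_1,g_2)=4$.

Let $Y$ be the set of $(z_1,z_2,z_3)\in\Gamma$ with $z_j=0$ for at least one $j$. Then $|Y|=8^3-7^3=169$.

Choose six distinct elements $t_0,t_1,t_{11},t_{12},t_{21},t_{22}$ of $\Gamma\setminus Y$ with
$$t_{11}+t_{12}+t_{21}+t_{22}=0 .$$
For the last four one may take $(x,e,e)$, where $e\ne0$ is fixed and $x$ runs over an affine plane of $G$ not containing $0$.

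Fix a partition $\Gamma=S_0\sqcup S_1$ with $|S_0|=|S_1|=256$ such that
$$Y\cup\{t_0,t_{11},t_{12},t_{21},t_{22}\}\subset S_0,\qquad t_1\in S_1 .$$
Call an element of $\Gamma$ *spare* if it is not in $Y$ and is not one of the six chosen elements. There are 82 spare elements in $S_0$ and 255 in $S_1$.

Finally, let $W$ be the 256-fold tensor power of $\frac1{\sqrt2}\begin{pmatrix}1&1\\1&-1\end{pmatrix}$. It is a flat real orthogonal matrix of order $\rho$, and its first column is constant.

**Lemma 1 (orthogonal design).** *There are real $\rho\times\rho$ matrices $E_z$, $z\in\Gamma$, with all entries $\pm\rho^{-1/2}$, that have the following property. If $\nu\in\{0,1\}$ and real numbers $b_z$ satisfy $\sum_{z\in S_\nu}b_z^2=1$, then $\sum_{z\in S_\nu}b_zE_z$ is orthogonal.*

*Proof.* For $1\le j\le256$ put
$$\gamma_j=\begin{pmatrix}1&0\\0&-1\end{pmatrix}^{\otimes(j-1)}\otimes\begin{pmatrix}0&1\\1&0\end{pmatrix}\otimes \mathrm{Id}_2^{\otimes(256-j)} .$$
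These are symmetric signed permutation matrices, and they anticommute in pairs. So for real $b_j$ the matrix $\sum b_j\gamma_j$ is symmetric, with square $(\sum b_j^2)\mathrm{Id}$. For each $\nu$, let $(E_z)_{z\in S_\nu}$ enumerate the matrices $\gamma_jW$. ∎

**Lemma 2 (class sizes).** *Let $r$ be the remainder of $n$ modulo $M$, so that $r$ is odd. There are orders $m_1,\dots,m_k$ of real Hadamard matrices such that the numbers $h_I=\rho m_I$ have the following properties.*

* (a) $N:=n-r=L\sum_{I}h_I$.
* (b) $(\rho+6)n\le256\,h_I^2\le(\rho+7)n$ *for all $I$.*
* (c) *The set $\{1,\dots,k\}$ is partitioned into batches, each of size $g_1$ or $g_2$, and $h_I$ is constant on each batch. In particular, $k$ is even.*

*Proof.* Condition (b) says that $m_I\in[c_1\sqrt n,c_2\sqrt n]$, for certain absolute constants $0<c_1<c_2$. Let $\mathcal A$ be the set of integers $(p+1)/4$, where $p\equiv3\pmod4$ is prime and $p+1$ lies in this interval. Then
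$$|\mathcal A|\sim(c_2-c_1)\sqrt n/\log n .$$

We claim that $\gcd\mathcal A=1$. Suppose a prime $\ell$ divides every element of $\mathcal A$. Then $|\mathcal A|\le(c_2-c_1)\sqrt n/(4\ell)+1$, so $\ell\le\log n$ for large $n$. There are $\varphi(4\ell)/2\ge2$ reduced classes modulo $4\ell$ that are congruent to 3 modulo 4. By Siegel–Walfisz, each contains a prime $p$ with $p+1$ in our interval. A class other than $-1$ gives a contradiction.

Consequently the set $\mathcal B=(g_1/4)\mathcal A\cup(g_2/4)\mathcal A$ has greatest common divisor 1. Its largest element is $O(\sqrt n)$ and $|\mathcal B|\to\infty$, so $2(\max\mathcal B)^2/|\mathcal B|=o(n)$. By Erdős–Graham, $N/M$ is a sum of elements of $\mathcal B$, with repetitions allowed.

Each summand has the form $gm/16$, where $g\in\{g_1,g_2\}$ and $m\in4\mathcal A$ is a Paley order. For each summand create a batch of $g$ indices $I$ with $m_I=m$. Then $N=(M/16)\sum_I m_I=L\sum_Ih_I$. ∎

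Fix these sizes, and call the indices $I\in\{1,\dots,k\}$ *classes*. The next lemma constructs the border. What matters is that the block $X$ is real.

**Lemma 3 (border).** *There is a unitary matrix $\begin{pmatrix}D&B\\C&X\end{pmatrix}$ of order $r+k$ such that $X$ is a real $k\times k$ matrix and, for all indices,*
$$|D_{jl}|^2=\frac1n,\qquad |B_{jI}|^2=|C_{Ij}|^2=\frac{Lh_I}n .$$

*Proof.* Index the first $r$ coordinates by the integers $j$ with $|j|\le(r-1)/2$. Let $\Phi_{jl}=r^{-1/2}e^{2\pi ijl/r}$.

We define an $r\times k$ matrix $V$ and a $k\times r$ matrix $Z$ batch by batch. Number the members of a batch of size $g$ by $x=0,\dots,g-1$. Since $r<g$, we may choose $r$ distinct rows $(\varepsilon_{jx})_x$ of a real Hadamard matrix of order $g$. For the class $I$ with number $x$, put
$$V_{jI}=\sqrt{Lh_I/N}\;\varepsilon_{jx},\qquad Z_{Ij}=\sqrt{Lh_I/N}\;e^{2\pi ijx/g}.$$
Orthogonality within each batch, together with Lemma 2(a), gives $VV^T=Z^*Z=\mathrm{Id}_r$.

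The matrix $Z\Phi^*$ has orthonormal columns. It is real, because in each of its entries the terms with indices $j$ and $-j$ are complex conjugates. Hence there is a real orthogonal $k\times k$ matrix $Q$ with $QV^T=Z\Phi^*$.

Put $c=\sqrt{r/n}$ and $s=\sqrt{N/n}$, and consider
$$\begin{pmatrix}\mathrm{Id}&0\\0&Q\end{pmatrix}
\begin{pmatrix}c\,\mathrm{Id}&sV\\sV^T&\mathrm{Id}-(1+c)V^TV\end{pmatrix}
\begin{pmatrix}\Phi&0\\0&\mathrm{Id}\end{pmatrix}
=\begin{pmatrix}c\Phi&sV\\sZ&Q\bigl(\mathrm{Id}-(1+c)V^TV\bigr)\end{pmatrix}.$$
The middle factor is real symmetric and squares to the identity. So the product is unitary, and its blocks have the stated properties. ∎

In particular, $\|X\|\le1$, and both row $I$ and column $I$ of $X$ have squared norm $1-rLh_I/n$.

Next we distribute $X$ over the subset $Y$ of $\Gamma$. All characters of $\Gamma$ take values $\pm1$.

**Lemma 4 (spreading).** *There are real $k\times k$ matrices $X_z$, $z\in\Gamma$, with the following properties.*

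* (a) *$X_z=0$ for $z\notin Y$.*
* (b) *The matrix $\widehat X(\chi)=\sum_z\chi(z)X_z$ equals $X$ for the trivial character $\chi$ of $\Gamma$, and is orthogonal for every other character.*
* (c) *The numbers $\eta_{IJ}=\sum_z(X_z)_{IJ}^2$ lie in $[0,1]$ and satisfy*
$$\sum_J\eta_{IJ}=\sum_J\eta_{JI}=1-rh_I/n .$$

*Proof.* We first show that $X$ is a sum of exactly seven real orthogonal matrices. Since $k$ is even, the singular value decomposition reduces this to a $2\times2$ diagonal matrix with entries in $[0,1]$. Write that matrix as
$$\mathrm{Id}+(a-1)\mathrm{Id}+\tfrac b2\operatorname{diag}(1,-1)+\tfrac b2\operatorname{diag}(1,-1),\qquad 0\le a\le1,\quad |b|\le1 .$$
For real $t$ with $|t|\le2$, the matrix $t\,\mathrm{Id}_2$ is the sum of a rotation and its inverse. So each of the last three terms is a sum of two orthogonal matrices, which makes seven in all.

After changing signs, we obtain orthogonal matrices $Q_T$, indexed by the seven nonempty sets $T\subseteq\{1,2,3\}$, such that
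$$\sum_{T\subseteq\{1,2,3\}}(-1)^{|T|}Q_T=0,\qquad\text{where }Q_\varnothing=X .$$
For a character $\chi=(\chi_1,\chi_2,\chi_3)$ of $\Gamma$, put $T(\chi)=\{j:\chi_j\ne1\}$. Define
$$X_z=\frac1L\sum_\chi\chi(z)\,Q_{T(\chi)} .$$
Fourier inversion gives $\widehat X(\chi)=Q_{T(\chi)}$, which proves (b).

If $z\notin Y$, then $\sum_{\chi_j\ne1}\chi_j(z_j)=-1$ for each $j$. Hence $X_z=L^{-1}\sum_T(-1)^{|T|}Q_T=0$, which proves (a).

By Parseval's identity, $\eta_{IJ}=L^{-1}\sum_\chi\widehat X(\chi)_{IJ}^2\le1$. Summing along row $I$ or column $I$ gives
$$L^{-1}\bigl((L-1)+(1-rLh_I/n)\bigr)=1-rh_I/n .$$
This proves (c). ∎

## 4. Proof of Theorem A

Put
$$\tau_{IJ}=\frac{256\,h_Ih_J}{n}-\rho,\qquad e_I=h_I-2k\rho-1 .$$
By Lemma 2(b), $6\le\tau_{IJ}\le7$. By Lemma 2(a), $\sum_J2\tau_{IJ}=h_IN/n-2k\rho$. Combining this with Lemma 4(c) and $N+r=n$, we obtain
$$\sum_J(2\tau_{IJ}-\eta_{IJ})=\sum_J(2\tau_{JI}-\eta_{JI})=e_I\in\mathbb Z. \tag{1}$$

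### Step 1. The small direct summands

A *cell* is a triple $(I,J,z)$, where $I,J$ are classes and $z\in\Gamma$.

A *piece* is a real orthogonal matrix of order 1 or 2 with the following extra data. Each row and each column is labelled by a class. Each entry carries an element of $\Gamma$, and in a piece of order 2 these four elements sum to zero.

An entry with row label $I$ and column label $J$ that carries $z$ is said to *occupy* the cell $(I,J,z)$. The *weight* of an entry is its square. For $0\le\theta\le1$ put
$$R(\theta)=\begin{pmatrix}\sqrt\theta&\sqrt{1-\theta}\\-\sqrt{1-\theta}&\sqrt\theta\end{pmatrix}.$$
We use three kinds of pieces.

**Switches.** These will carry the parameters. By Lemma 2(c), we can split the classes into pairs $\{I,I'\}$ with $h_I=h_{I'}$. Put $\phi_{IJ}=\{\tau_{IJ}\}$, so that $\phi_{IJ}=\phi_{I'J}$.

For each pair $I<I'$ and each class $J$, take the piece $R(\phi_{IJ})$. Label its rows $I$ and $I'$, and label both columns $J$. Its diagonal entries carry $t_1$ and its off-diagonal entries carry $t_0$.

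Thus, for all $I$ and $J$, the cell $(I,J,t_1)$ receives weight $\phi_{IJ}$ and the cell $(I,J,t_0)$ receives weight $1-\phi_{IJ}$.

**Transfers.** Put
$$b_{IJ}=\tau_{IJ}-\eta_{IJ}-(1-\phi_{IJ})\in[4,7].$$
Since $b_{IJ}\equiv2\tau_{IJ}-\eta_{IJ}\pmod1$, equation (1) shows that all row and column sums of $(b_{IJ})$ are integers. For $0\le I,J\le k$ put
$$\theta_{IJ}=\Bigl\{\sum_{x\le I}\ \sum_{y\le J}b_{xy}\Bigr\}.$$
Then $\theta_{IJ}=0$ whenever $I$ or $J$ belongs to $\{0,k\}$.

For $1\le I,J<k$, take the piece $R(\theta_{IJ})$. Label its rows $I,I+1$ and its columns $J,J+1$. Its entry in position $(x,y)$ carries $t_{xy}$.

Let $w_{IJ}$ be the total weight that the transfers put into the cells $(I,J,\cdot)$. At most four entries contribute, and they carry different elements $t_{xy}$. Hence $0\le w_{IJ}\le4$. Moreover,
$$w_{IJ}\equiv\theta_{IJ}-\theta_{I,J-1}-\theta_{I-1,J}+\theta_{I-1,J-1}\equiv b_{IJ}\pmod1 .$$
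This also holds when $I$ or $J$ equals $1$ or $k$, because the absent pieces correspond to terms with $\theta=0$. Therefore $b_{IJ}-w_{IJ}$ is an integer between 0 and 7.

**Fillers.** For each $I,J$, take copies of the $1\times1$ piece $(1)$, with row label $I$ and column label $J$. Take $b_{IJ}-w_{IJ}$ copies carrying distinct spare elements of $S_0$, and $\lfloor\tau_{IJ}\rfloor$ copies carrying distinct spare elements of $S_1$.

By construction, no cell is occupied twice, and no cell with $z\in Y$ is occupied. Define
$$a_{IJz}=\begin{cases}(X_z)_{IJ}&\text{if }z\in Y,\\ \text{the entry occupying }(I,J,z)&\text{if there is one},\\0&\text{otherwise.}\end{cases}$$
Then $|a_{IJz}|\le1$, and
$$\sum_{z\in S_\nu}a_{IJz}^2=\tau_{IJ}\qquad(\nu=0,1). \tag{2}$$
Indeed, for $\nu=0$ the sum is $\eta_{IJ}+(1-\phi_{IJ})+w_{IJ}+(b_{IJ}-w_{IJ})$. For $\nu=1$ it is $\phi_{IJ}+\lfloor\tau_{IJ}\rfloor$.

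Every row of a piece has total weight 1. So the number of rows labelled $I$, over all pieces, equals the total weight of the occupied cells $(I,\cdot,\cdot)$. By (2), this weight is $\sum_J(2\tau_{IJ}-\eta_{IJ})$. The same argument applies to columns. By (1),
$$\text{exactly $e_I$ rows and exactly $e_I$ columns of pieces are labelled $I$.} \tag{3}$$
In particular $e_I\ge0$, and hence $m_I>2k$.

### Step 2. Flat bases

A real Hadamard matrix of order $m_I$, normalized to have a row of ones, gives an orthonormal basis of $\mathbb R^{m_I}$. This basis consists of flat vectors and contains the positive constant unit vector. Choose $2k$ of its nonconstant vectors and name them $f_I^{J,\nu}$, where $1\le J\le k$ and $\nu\in\{0,1\}$.

Tensor the $\rho$ columns of $W$ with the remaining $m_I-2k$ basis vectors. This gives $\rho(m_I-2k)=e_I+1$ flat real orthonormal vectors in $\mathbb C^{h_I}=\mathbb C^\rho\otimes\mathbb C^{m_I}$. One of them is the positive constant unit vector, which we call $o_I$. Call the other $e_I$ vectors the *free vectors* of class $I$. We have an orthogonal decomposition
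$$\mathbb C^{h_I}=\mathbb C\,o_I\ \oplus\ \operatorname{span}(\text{free vectors})\ \oplus\ \bigoplus_{J,\nu}\mathbb C^\rho\otimes f_I^{J,\nu}. \tag{4}$$

By (3), we can assign the free vectors of class $I$ bijectively to the rows labelled $I$. Independently, we assign them bijectively to the columns labelled $I$.

For an occupied cell $(I,J,z)$, let $u_{IJz}\in\mathbb R^{h_I}$ and $v_{IJz}\in\mathbb R^{h_J}$ be the vectors assigned to the row and the column of the occupying entry. For every other cell put $u_{IJz}=o_I$ and $v_{IJz}=o_J$.

### Step 3. Flat blocks

Since $h_Ih_J/n\ge\rho/256>1$, we can define positive real numbers
$$\beta_{IJz}=\sqrt{\frac{h_Ih_J/n-a_{IJz}^2}{\rho}} .$$
By (2) and the definition of $\tau_{IJ}$,
$$\sum_{z\in S_\nu}\beta_{IJz}^2=\frac{256\,h_Ih_J/n-\tau_{IJ}}{\rho}=1\qquad(\nu=0,1). \tag{5}$$

Choose $\alpha_{IJ}\in\mathbb T$ subject only to $\alpha_{I'J}=\bar\alpha_{IJ}$ for each pair $\{I,I'\}$. This leaves $k^2/2$ free parameters.

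For $z\in S_\nu$ define the $h_I\times h_J$ matrix
$$A_z^{IJ}=(\alpha_{IJ})^{\nu}\Bigl(a_{IJz}\,u_{IJz}v_{IJz}^T+i\,\beta_{IJz}\,E_z\otimes f_I^{J,\nu}\bigl(f_J^{I,\nu}\bigr)^T\Bigr). \tag{6}$$
Inside the large parentheses, every entry has real part $\pm a_{IJz}/\sqrt{h_Ih_J}$ and imaginary part $\pm\beta_{IJz}/\sqrt{\rho m_Im_J}$. Since $h_Ih_J=\rho^2m_Im_J$, every entry of $A_z^{IJ}$ has squared modulus
$$\frac{a_{IJz}^2+\rho\,\beta_{IJz}^2}{h_Ih_J}=\frac1n. \tag{7}$$

Let $\mathcal H=\bigoplus_I\mathbb C^{h_I}$, and let $A_z$ be the operator on $\mathcal H$ with blocks $A_z^{IJ}$. Put $\mathcal O=\operatorname{span}(o_1,\dots,o_k)$.

**Lemma 5.** *For every character $\chi$ of $\Gamma$, the operator $\widehat A(\chi)=\sum_z\chi(z)A_z$ is the direct sum of $\widehat X(\chi)$, acting on $\mathcal O$ in the basis $(o_I)$, and a unitary operator on $\mathcal O^\perp$.*

*Proof.* Sort the terms coming from (6) into three groups.

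*First terms with $z\in Y$.* Since $Y\subset S_0$, these carry no parameter. By Lemma 4(a) they add up to $\sum_{I,J}\widehat X(\chi)_{IJ}\,o_Io_J^T$.

*First terms with $z\notin Y$.* Only occupied cells contribute, and we group them by piece. The terms of one piece map the span of the vectors assigned to its columns into the span of the vectors assigned to its rows. They vanish on the orthogonal complement of the first span.

The matrix of this map is the piece itself, with two changes. First, an entry carrying $z$ is multiplied by $\chi(z)$. In a piece of order 2 the four signs have product 1, so this amounts to changing the signs of rows and columns. Second, entries carrying an element of $S_1$ are multiplied by a parameter. A transfer has no such entry. A filler remains a unimodular scalar. In a switch the two diagonal entries are multiplied by $\alpha_{IJ}$ and $\alpha_{I'J}=\bar\alpha_{IJ}$, so (P) applies. In all cases the matrix is unitary.

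*Second terms.* Fix $I,J,\nu$. The second terms with $z\in S_\nu$ map $\mathbb C^\rho\otimes f_J^{I,\nu}$ to $\mathbb C^\rho\otimes f_I^{J,\nu}$ by the matrix
$$i\,(\alpha_{IJ})^\nu\sum_{z\in S_\nu}\chi(z)\,\beta_{IJz}\,E_z ,$$
and vanish on the orthogonal complement of $\mathbb C^\rho\otimes f_J^{I,\nu}$. This matrix is unitary by (5) and Lemma 1.

By (4) and the two bijections of Step 2, the domains of the unitary maps in the last two groups form an orthogonal decomposition of $\mathcal O^\perp$. So do their ranges. The lemma follows. ∎

### Step 4. Assembly

Let $A=(A_{x+y})_{x,y\in\Gamma}$. This matrix acts on $\mathbb C^\Gamma\otimes\mathcal H$, which has dimension $L\sum_Ih_I=N$. For each character $\chi$ and each $\xi\in\mathcal H$,
$$A(\chi\otimes \xi)=\chi\otimes\widehat A(\chi)\xi .$$

Let $\Pi:\mathbb C^k\to\mathbb C^\Gamma\otimes\mathcal H$ be the isometry whose $I$th column is $L^{-1/2}\,\mathbf 1\otimes o_I$. Every row of $\Pi$ has exactly one nonzero entry. For a row belonging to class $I$, this entry lies in column $I$ and equals $(Lh_I)^{-1/2}$.

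By Lemmas 4(b) and 5, $A$ is the direct sum of $X$, acting on the range of $\Pi$, and a unitary operator on the orthogonal complement of that range.

With $D,B,C$ from Lemma 3, define the matrix of order $r+N=n$
$$U(\alpha)=\begin{pmatrix}D&B\,\Pi^T\\ \Pi\,C&A\end{pmatrix}.$$

**It is unitary.** On $\mathbb C^r\oplus\operatorname{range}\Pi$ it acts as the unitary matrix of Lemma 3. On the orthogonal complement it acts as the unitary summand of $A$.

**It is flat.** The entries of $D$, $B\Pi^T$ and $\Pi C$ have modulus $n^{-1/2}$, by Lemma 3 and the description of $\Pi$. The entries of $A$ have modulus $n^{-1/2}$ by (7).

Thus $\sqrt n\,U(\alpha)$ is a complex Hadamard matrix for every choice of the parameters.

**The parameters are independent.** Since $r\ge1$, the first row and column of $U(\alpha)$ lie in the border and do not depend on $\alpha$. Dephasing therefore multiplies each entry by a constant. By (6), each entry of the dephased matrix is a constant times $1$ or a constant times some $\alpha_{IJ}$, and every $\alpha_{IJ}$ occurs. So we obtain an affine family with $k^2/2$ parameters.

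**Their number is linear in $n$.** Lemma 2(a) and (b) give $N\le Lk\sqrt{(\rho+7)n/256}$. Since $N>n-M$, for large $n$ we get
$$\frac{k^2}2\ \ge\ \frac{N^2}{2^{11}(\rho+7)\,n}\ \ge\ 2^{-268}\,n .$$
This proves Theorem A. ∎

The Corollary follows from Theorem A and the standard correspondence [Po, H]. Let $\mathcal D$ be the diagonal subalgebra of $M_n(\mathbb C)$. For a unitary $U$, the pair $(\mathcal D,U\mathcal DU^*)$ is orthogonal exactly when $U$ is flat. Two such ordered pairs are isomorphic exactly when the corresponding Hadamard matrices are equivalent.
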